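\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}

\title{On subvarieties of small codimension in Siegel modular varieties}
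\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F46, 14K10, 32U40}


\keywords{Siegel modular forms, zero divisors, equidistribution, periods of abelian varieties, Seshadri constants}

\begin{abstract}
We prove that subvarieties of codimension $o(g)$ in Siegel modular varieties of degree $g$ become equidistributed as $g\to\infty$, uniformly in the subvariety and in the level. In particular, the zero divisors of arbitrary Siegel modular forms equidistribute in the degree aspect. We also show that the lower bounds of Buser--Sarnak for periods and of Lazarsfeld for Seshadri constants persist, up to an explicit factor, on every subvariety of codimension less than $(g-1)/8$. In codimension $g-1$ these properties fail.
\end{abstract}

\maketitle

\section{Introduction}

How are the zeros of a modular form distributed? For Hecke cusp forms of growing weight on $\SL_2(\ZZ)$, they become equidistributed by the work of Rudnick \cite{Rud05} and Holowinsky--Soundararajan \cite{HS10}. Marshall \cite{Mar11} extended this to Hilbert modular forms. For Siegel modular forms the same behaviour is expected, in view of the mass equidistribution conjecture of Cogdell and Luo \cite{CL11}. It was established for Saito--Kurokawa lifts by J\"a\"asaari, Lester and Saha \cite{JLS24} under the generalized Riemann hypothesis. Equidistribution is also known for the zeros of random sections of positive line bundles \cite{SZ99} and for strongly special subvarieties of Shimura varieties \cite{CU05}.

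Each of these results needs a Hecke symmetry, randomness or homogeneity. In degree one some assumption is indispensable, because the zeros of a modular form can be prescribed. In this paper we solve the equidistribution problem in the degree aspect, and we find that there no assumption is needed. When the degree $g$ is large, the zero divisor of every Siegel modular form, of any weight and level, is close to being equidistributed. The same is true for every subvariety of codimension $o(g)$. We do not settle the conjecture for eigenforms of fixed degree and growing weight (see Remark \ref{rem:fixed}).

\subsection{Siegel modular varieties}
Let $G=\Sp_{2g}(\RR)$ with $g\geq 2$. It acts on the Siegel upper half-space $\HH_g$, which has dimension $n=g(g+1)/2$. We write $z=u+iy$ for its points and use the invariant metric $\tr(y^{-1}dz\,y^{-1}d\bar z)$. A point $z$ defines the principally polarized abelian variety $A_z=\CC^g/(z\ZZ^g+\ZZ^g)$ and the positive definite quadratic form
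$$
Q_z(p,q)=p^t y p+(up+q)^t y^{-1}(up+q), \quad (p,q)\in\RR^{2g},
$$
which gives the squared lengths of the periods of $A_z$. The Buser--Sarnak invariant is
$$
m(z)=\min\{Q_z(v): 0\neq v\in\ZZ^{2g}\}.
$$
We compare two points by means of
$$
d(x,z)=\min\{t\geq 0: e^{-t}Q_x\leq Q_z\leq e^{t}Q_x\}.
$$
This is the Kobayashi distance of $\HH_g$, up to normalization. It is $G$-invariant, and $\log m$ is $1$-Lipschitz for it.

Let $\Gamma$ be a subgroup of finite index in $\Sp_{2g}(\ZZ)$ and $X=\Gamma\backslash\HH_g$. For the full group we write $X=\cA_g$. We denote the invariant probability measure on $X$ by $\mu$, and the induced distance again by $d$. A subvariety will always be nonempty, closed, algebraic and of pure codimension $r\geq1$.

\begin{definition}
Let $Z\subset X$ be a subvariety. If $\Gamma$ is torsion-free, then $\nu_Z$ is the Riemannian volume measure on the smooth locus of $Z$, scaled to have total mass one. In general, we take the preimage of $Z$ in a finite cover defined by a torsion-free subgroup and push its measure forward to $X$. The ratio $\vol(Z)/\vol(X)$ is computed on the same cover.
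\end{definition}

The volume of $Z$ is finite; in the range that we need this also follows from \S\ref{sec:cusps}. For an effective cycle we weight the components by their multiplicities. The resulting measure is a convex combination of the measures of the components, so the estimates for $\nu_Z$ below apply to it as well.

\subsection{Main results}
The following theorem is the principal result of the paper. Its constants depend neither on $\Gamma$ nor on the degree or the singularities of $Z$.

\begin{theorem}\label{th:main}
Let $Z\subset X$ be a subvariety of codimension $r$, and let $127\sqrt{r/g}\leq\delta\leq 1$. There is a probability measure on $X\times X$ with marginals $\nu_Z$ and $\mu$ for which the set $\{d>\delta\}$ has measure at most $2e^{-g\delta^2/150}$. In particular, every bounded function $f$ on $X$ which is Lipschitz for $d$ satisfies
$$
\Big|\int f\,d\nu_Z-\int f\,d\mu\Big|\leq \delta\Lip(f)+4e^{-g\delta^2/150}\sup|f|.
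$$
\end{theorem}

Thus the $\delta$-neighbourhood of $Z$ covers all of $X$ except for a set of measure at most $2e^{-g\delta^2/150}$. If $r=o(g)$, we can choose $\delta$ such that both error terms tend to zero. The choice $r=1$ and $\delta=127\sqrt{(\log g)/g}$ gives the result on zeros.

\begin{corollary}\label{cor:zeros}
Let $Z$ be the zero divisor of a nonzero Siegel modular form of positive weight on $\Gamma$. Then
$$
\int f\,d\nu_Z=\int f\,d\mu+O\Big(\sqrt{\frac{\log g}{g}}\,\big(\Lip(f)+\sup|f|\big)\Big)
$$
with an absolute implied constant.
\end{corollary}

Our second result concerns periods. Buser and Sarnak \cite{BS94} showed that most points of $\cA_g$ satisfy $m\geq(1-o(1))g/(\pi e)$, whereas Jacobians satisfy $m=O(\log g)$. We prove that such short periods cannot occur along a subvariety of small codimension.

\begin{theorem}\label{th:periods}
Let $Z\subset X$ be a subvariety of codimension $r<(g-1)/8$. For all $\theta>0$ we have
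$$
\nu_Z\Big\{m\leq \theta\Big(1-\frac{8r}{g-1}\Big)\frac{g}{\pi e}\Big\}\leq 2(g+1)^{3/2}\theta^{g/2}.
$$
Moreover, along any sequence of subvarieties with $g\to\infty$ and $r=o(g)$, the function $\pi e\,m/g$ tends to $1$ in $\nu_Z$-probability.
\end{theorem}

Let $\varepsilon(A)$ be the Seshadri constant of the principal polarization of $A$. It is at most $(g!)^{1/g}\sim g/e$. Lazarsfeld \cite{Laz96} proved that it is at least $(1-o(1))g/(4e)$ at a very general point of $\cA_g$. That statement gives no information on a given hypersurface, such as the locus of abelian varieties with singular theta divisor. The next corollary applies to all of them.

\begin{corollary}\label{cor:Seshadri}
Let $Z\subset\cA_g$ be irreducible of codimension $r<(g-1)/8$. A very general point $A$ of $Z$ satisfies
$$
\varepsilon(A)\geq (g+1)^{-4/g}\Big(1-\frac{8r}{g-1}\Big)\frac{g}{4e}.
$$
\end{corollary}

Finally, for fixed $g$ the volume of a subvariety of small codimension grows linearly with the index of $\Gamma$.

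\begin{theorem}\label{th:volume}
There is a constant $c_g>0$, independent of $\Gamma$, such that $\vol(Z)\geq c_g\vol(X)$ for every subvariety $Z\subset X$ of codimension $r<(g+1)/8$.
\end{theorem}

All three theorems come from one estimate. We smooth $\nu_Z$ with the Berezin kernel of parameter $s>g$ and obtain a probability density $h_s$ on $X$. For $4r<g$ we then combine the following facts:
\begin{itemize}
\item[(a)] The function $h_s$ is square integrable, because $Z$ is algebraic;
\item[(b)] It satisfies $\Delta h_s\geq -rs\,h_s$, because by Stokes' theorem only the $r$ normal directions of $Z$ contribute to the Laplacian;
\item[(c)] The spectral gap of $\Delta$ on $X$ is at least $g(g+1)/8$.
\end{itemize}
When $rs$ is smaller than the spectral gap, these facts bound the variance of $h_s$ in terms of $g$, $r$ and $s$ alone.

The closest earlier work is that of Fr\k{a}czyk and Lowe \cite{FL24}. They proved linear lower bounds for the volume of minimal submanifolds of small codimension in compact quotients of the octonionic hyperbolic plane and of the symmetric space of $\SL_n(\RR)$. The idea of opposing the growth of a minimal submanifold to the decay of matrix coefficients is due to them, and Theorem \ref{th:volume} is an analogue of their result. The Berezin kernel turns this idea into the differential inequality (b), in which the dimension does not appear. This is what allows us to let $g$ tend to infinity.

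The paper is organized in the following way. In \S\ref{sec:kernel} we collect the properties of the Berezin kernel and derive (c) from a theorem of Howe and Oh. In \S\ref{sec:cusps} we bound the volume of $Z$ near the cusps. In \S\ref{sec:density} we prove (a), (b) and the variance estimate. The results stated above are deduced in \S\ref{sec:proofs}.

\section{The Berezin kernel and the spectral gap}\label{sec:kernel}
All of our statements descend from a finite cover of $X$. From now on we therefore assume that $\Gamma$ is torsion-free.

Let $\omega=-\ddb\log\det y$. The Laplace--Beltrami operator is $\Delta f=\tr_\omega(\ddb f)$. The Cayley transform $w=(z-i)(z+i)^{-1}$ identifies $\HH_g$ with the set of symmetric complex matrices of operator norm $\|w\|<1$. We put $|w|^2=\tr(w\bar w)$. In this model the invariant measure is a multiple of $\det(1-w\bar w)^{-g-1}dw$, and $\omega=i\tr(dw\wedge d\bar w)$ at the origin. The stabilizer $K\cong\mathrm U(g)$ of the origin acts by $w\mapsto kwk^t$. This action is irreducible and contains the scalars of modulus one. Hence every smooth function satisfies
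\begin{equation}\label{eq:Taylor}
\int_K f(kwk^t)\,dk=f(0)+\frac{|w|^2}{n}\Delta f(0)+O(|w|^3).
\end{equation}

Every $K$-orbit contains a point $z=i\operatorname{diag}(e^{d_1},\dots,e^{d_g})$ with $d_j\geq0$. The singular values of $w$ are then $\tanh(d_j/2)$, and the eigenvalues of $Q_z$ are $e^{\pm d_j}$. In particular,
\begin{equation}\label{eq:distance}
\|w\|=\tanh\big(d(i,z)/2\big).
\end{equation}
The metric restricts to $\sum (dd_j)^2$ on the flat of such diagonal points, and the gradient of a $K$-invariant function is tangent to this flat.

\subsection{The Berezin kernel}
We define
$$
\varphi(x,z)=\log\frac{|\det(z-\bar x)|^2}{4^g\det(\operatorname{Im}x)\det(\operatorname{Im}z)}, \quad x,z\in\HH_g.
$$
This function is symmetric and $G$-invariant, and $\ddb\varphi=\omega$ in either variable. If $w'$ and $w$ are the Cayley transforms of $x$ and $z$, then
$$
\varphi(x,z)=\log|\det(1-w'\bar w)|^2-\log\det(1-w'\bar w')-\log\det(1-w\bar w).
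$$
The derivatives of positive order with respect to $w'$ at $w'=0$ are polynomials in $w$ and $\bar w$, so they are bounded. By invariance, each covariant derivative of positive order of $\varphi$ in one variable is uniformly bounded.

The integral of $\det(1-w\bar w)^{s-g-1}$ converges for $s>g$ (see \cite{Hua63}). For such $s$ the Berezin kernel \cite{Ber75} is
$$
B_s(x,z)=b_s e^{-s\varphi(x,z)},
$$
where $b_s>0$ is determined by $\int B_s(x,z)\,d\vol(z)=1$. We also write $B_s$ for the integral operator with this kernel. It acts on functions on $X$, and by symmetry it is a contraction of $L^2(X,\mu)$.

Any two points of $\HH_g$ are interchanged by an element of $G$, namely the geodesic symmetry at their midpoint. Every $G$-invariant function of two points is therefore symmetric. Applying this to $\Delta_xB_s$, we get
\begin{equation}\label{eq:swap}
\Delta_xB_s(x,z)=\Delta_zB_s(x,z).
\end{equation}

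The next two lemmas describe how far the kernel moves a point.

\begin{lemma}\label{lem:mean}
For $s>g+1$ and $v\in\RR^{2g}$ we have
$$
\int B_s(x,z)Q_z(v)\,d\vol(z)=\frac{s}{s-g-1}\,Q_x(v).
$$
\end{lemma}

\begin{proof}
We may assume that $x$ is the origin. Let $\psi(z)=\frac12\tr Q_z=\sum\cosh d_j$. The group $K$ is transitive on the unit sphere of $\RR^{2g}$, so the $K$-average of $z\mapsto Q_z(v)$ is $Q_x(v)\psi(z)/g$. We have $\psi=g+2|w|^2+O(|w|^4)$. Thus \eqref{eq:Taylor} gives $\Delta Q_z(v)=(g+1)Q_z(v)$ at the origin for all $v$, and hence everywhere by equivariance. It follows that $\Delta\psi=(g+1)\psi$.

From $\varphi=2\sum\log\cosh(d_j/2)$ we find
$$
\langle\nabla\psi,\nabla\varphi\rangle=\sum\sinh(d_j)\tanh(d_j/2)=\psi-g.
$$
Both $\psi$ and $|\nabla\psi|$ are $O(e^{\varphi})$, and $s-1>g$. We may therefore integrate by parts, which yields
$$
(g+1)\int\psi B_s=s\int(\psi-g)B_s.
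$$
Hence $\int\psi B_s=gs/(s-g-1)$, as required.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $\sigma=s-g-1>0$ and $\rho>0$. For the probability measure $B_s(i,z)\,d\vol(z)$, the set $\{\|w\|>\rho\}$ has measure at most $81^ge^{-\sigma\rho^2/4}$.
\end{lemma}

\begin{proof}
We use the standard net argument from random matrix theory. On the Euclidean space of symmetric complex matrices, the density of the measure is proportional to $e^{-\sigma|w|^2}H(w)$, where
$$
H(w)=\exp\Big(-\sigma\sum_{j\geq2}\frac1j\tr\big((w\bar w)^j\big)\Big)
$$
for $\|w\|<1$, and $H(w)=0$ otherwise. Each trace is a power of a Schatten norm, so $H$ is even and log-concave. By Pr\'ekopa's theorem \cite{Pre73}, a convolution of log-concave functions is log-concave. The convolution of $H$ with $e^{-\sigma|w|^2}$ is also even, so it takes its maximum at $0$. Let $\ell$ be a real linear form of norm at most one. Completing the square, we see that the mean of $e^{t\ell}$ is at most $e^{t^2/(4\sigma)}$. With $t=\sigma\rho$ we conclude that $\{\ell>\rho/2\}$ has measure at most $e^{-\sigma\rho^2/4}$.

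Since $w$ is symmetric, $\|w\|$ is the maximum of $\ell_v(w)=\operatorname{Re}(v^twv)$ over the unit vectors $v\in\CC^g$. Each $\ell_v$ has norm at most one. The unit sphere has a $\frac14$-net with at most $9^{2g}$ points, and the maximum of $\ell_v(w)$ on this net is at least $\|w\|/2$. The lemma follows by summing over the net.
\end{proof}

\subsection{The spectral gap}
For $0<\rho<1$ we define an averaging operator on functions on $X$. Using the bounded model, we set
$$
(P_\rho f)(\gamma\cdot 0)=\int_K f(\gamma\cdot\rho kk^t)\,dk,\quad \gamma\in G.
$$
It averages over points at distance $t$, where $\rho=\tanh(t/2)$. It is the operator attached to the double coset $Ka_tK$ of $a_t=\operatorname{diag}(e^{t/2}1_g,e^{-t/2}1_g)$. This coset is stable under inversion, so $P_\rho$ is self-adjoint. The Harish-Chandra function of $\SL_2(\RR)$ at hyperbolic distance $t$ is
$$
\Xi(\rho)=\sqrt{1-\rho^2}\;{}_2F_1\big(\tfrac12,\tfrac12;1;\rho^2\big)=1-\frac{\rho^2}{4}+O(\rho^4).
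$$
The following bound goes back to Howe \cite{How82}. It is the case of Oh's theorem in which the strongly orthogonal system consists of the $g$ positive long roots.

\begin{theorem}[see Theorem 1.1 in \cite{Oh02}]\label{th:Oh}
Let $g\geq2$, and let $\pi$ be a unitary representation of $G$ without nonzero invariant vectors. If $v$ and $v'$ are $K$-invariant unit vectors, then $|\langle\pi(a_t)v,v'\rangle|\leq\Xi(\rho)^g$.
\end{theorem}

In what follows, $\|\cdot\|_2$ is the norm of $L^2(X,\mu)$, and
$$
\lambda=\frac n4=\frac{g(g+1)}8.
$$

\begin{corollary}\label{cor:gap}
Let $f\in L^2(X,\mu)$ have mean zero. Then $\|P_\rho f\|_2\leq e^{-g\rho^2/6}\|f\|_2$. If $f$ is smooth and $\nabla f$ is square integrable, then $\lambda\|f\|_2^2\leq\|\nabla f\|_2^2$.
\end{corollary}

\begin{proof}
Theorem \ref{th:Oh}, applied to the functions of mean zero in $L^2(\Gamma\backslash G)$, gives $\|P_\rho f\|_2\leq\Xi(\rho)^g\|f\|_2$. Since $(j+\frac12)^2\leq(j+1)(j+\frac13)$ for $j\geq 0$, a comparison of Taylor coefficients shows that ${}_2F_1(\frac12,\frac12;1;\rho^2)\leq(1-\rho^2)^{-1/3}$. Thus $\Xi(\rho)\leq(1-\rho^2)^{1/6}$, which proves the first claim.

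Now let $f$ be a smooth function of compact support minus its mean. We expand the inequality $\langle P_\rho f,f\rangle\leq\Xi(\rho)^g\|f\|_2^2$ at $\rho=0$ by means of \eqref{eq:Taylor}, where $|w|^2=g\rho^2$. The terms of order $\rho^2$ give $\frac gn\|\nabla f\|_2^2\geq\frac g4\|f\|_2^2$. The general case follows by approximation, because $X$ is complete.
\end{proof}

\section{An upper bound of the volume near the cusps}\label{sec:cusps}
In this section the implied constants may depend on $g$, $\Gamma$ and $Z$. The estimates serve only to show that certain integrals converge, and these constants will not enter the final results.

The mean value formula for symplectic lattices \cite{BS94} says that the $\mu$-average of the number of nonzero $v\in\ZZ^{2g}$ with $Q_z(v)\leq t$ equals the volume of a ball of radius $\sqrt t$ in $\RR^{2g}$. Such vectors come in pairs, so
\begin{equation}\label{eq:BS}
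\mu\{m\leq t\}\leq\frac{(\pi t)^g}{2\,g!}.
\end{equation}
In particular, $m^{-a}$ is integrable on $X$ for $0\leq a<g$.

Let $\widetilde Z\subset\HH_g$ be the preimage of $Z$, and let $D(x,\rho)$ be the Riemannian ball with centre $x$ and radius $\rho$.

\begin{proposition}\label{prop:cusps}
If $Z$ has codimension $r$, then $\vol(\widetilde Z\cap D(x,1))\ll m(x)^{-2r}$ for all $x\in\HH_g$.
\end{proposition}

\begin{proof}
Replacing $Z$ by its image in $\cA_g$ enlarges $\widetilde Z$ and preserves its dimension. We may thus suppose that $\widetilde Z$ is invariant under $\Sp_{2g}(\ZZ)$.

Let $\cF$ be Siegel's fundamental domain, and let $\cS$ be its Euclidean $\eta$-neighbourhood. On $\cF$ the matrix $u$ is bounded, and $y$ is Minkowski reduced with $y\gg1_g$. If $\eta$ is small, then $\cS$ lies in a Siegel set, so it is covered by finitely many translates of $\cF$. The map $\cF\to\cA_g$ is definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$, by a theorem of Peterzil and Starchenko \cite{PS13} (see also \cite{KUY16}). Hence the sets $\gamma(\widetilde Z\cap\cS)$, $\gamma\in G$, form a definable family of sets of real dimension at most $2(n-r)$.

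In a definable family, the number of connected components of an intersection with an affine subspace is uniformly bounded. By the Cauchy--Crofton formula, each member of our family meets a Euclidean ball of radius $\rho$ in a set of $2(n-r)$-dimensional volume $O(\rho^{2(n-r)})$. We choose $\gamma$ with $\gamma x=i$, and we use that the Euclidean and invariant metrics are comparable on $D(i,1)$. This gives
\begin{equation}\label{eq:Crofton}
\vol(\widetilde Z\cap\cS\cap D(x,\rho))\ll\rho^{2(n-r)},\quad x\in\HH_g,\ 0<\rho\leq1.
\end{equation}

For $x=u+iy\in\cF$, Minkowski reduction gives $\|y\|\ll y_{gg}$ and $m(x)\leq(y^{-1})_{gg}\ll y_{gg}^{-1}$. For $\rho\leq 1$, the Euclidean diameter of $D(x,\rho)$ is therefore $O(\rho\|y\|)=O(\rho/m(x))$. Since $m$ is bounded above, there is $c>0$ such that $c\,m(x)\leq1$ and $D(x,c\,m(x))\subset\cS$ for all $x\in\cF$. By \eqref{eq:Crofton} and the invariance of $\widetilde Z$ and $m$, we obtain
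$$
\vol(\widetilde Z\cap D(x,\rho))\ll\rho^{2(n-r)},\quad x\in\HH_g,\ 0<\rho\leq c\,m(x).
$$
On $D(x,1)$ the function $m$ varies by a bounded factor. We cover this ball by $O(\rho^{-2n})$ balls whose radius $\rho$ is a small fixed multiple of $m(x)$, and the proposition follows.
\end{proof}

Averaging over $x\in X$, we see that $\vol(Z)\ll\int m^{-2r}d\mu$, which is finite if $2r<g$.

\section{The density of a subvariety}\label{sec:density}
In this section we prove the estimate on which all our results rest. Let $Z\subset X$ have codimension $r<g/4$, and let $s>g$.

\begin{definition}
The density of $Z$ with parameter $s$ is the $\Gamma$-invariant function
$$
h_s(x)=\frac{\vol(X)}{\vol(Z)}\int_{\widetilde Z}B_s(x,z)\,d\vol_{\widetilde Z}(z).
$$
\end{definition}

Unfolding gives, for every measurable $f\geq0$ on $X$,
\begin{equation}\label{eq:unfold}
\int fh_s\,d\mu=\int B_sf\,d\nu_Z.
\end{equation}
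In particular, $h_s$ has mean one.

\begin{lemma}\label{lem:L2}
The function $h_s$ is finite and smooth, and $h_s$, $\nabla h_s$ and $\Delta h_s$ are square integrable on $X$.
\end{lemma}

\begin{proof}
As $\nabla\varphi$ is bounded, $B_s(x,z)$ changes by a bounded factor when $x$ or $z$ moves in a ball of radius one. Fubini's theorem and Proposition \ref{prop:cusps} imply
$$
h_s(x)\ll\int B_s(x,x')\vol(\widetilde Z\cap D(x',1))\,d\vol(x')\ll B_s(m^{-2r})(x).
$$
The function $m^{-2r}$ is square integrable because $4r<g$. Hence so is $h_s$. It is then finite at one point, and therefore at every point. Each derivative of $B_s$ in $x$ is $O(B_s)$, so we can differentiate under the integral, and $|\nabla h_s|+|\Delta h_s|\ll h_s$.
\end{proof}

\begin{proposition}\label{prop:sub}
We have $\Delta h_s\geq-rs\,h_s$.
\end{proposition}

\begin{proof}
We fix $x$ and consider $B=B_s(x,\cdot)$. Since $\ddb\varphi=\omega$, we have
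\begin{equation}\label{eq:Levi}
\ddb B=B\,(-s\omega+s^2\,i\partial\varphi\wedge\bar\partial\varphi)\geq-sB\,\omega.
\end{equation}
At a smooth point of $\widetilde Z$, let $T$ be its tangent space and $N$ the orthogonal complement of $T$. Then $\Delta B$ is the sum of the traces of the Hermitian form $\ddb B$ on $T$ and on $N$. The space $N$ has complex dimension $r$, so \eqref{eq:Levi} gives
\begin{equation}\label{eq:split}
\Delta B\geq\tr_T(\ddb B)-rsB.
\end{equation}

We claim that the first term on the right has integral zero over $\widetilde Z$. Up to a positive constant, this integral is $\int_{\widetilde Z}\ddb B\wedge\omega^{n-r-1}$. Choose smooth functions $0\leq\chi_j\leq1$ of compact support on $\HH_g$ with $\chi_j=1$ on $D(x,j)$ and $|\nabla\chi_j|\leq1$. By Lelong's theorem, integration over an analytic set is a closed current (see \cite[Chapter III]{Dem12}). Thus
$$
\int_{\widetilde Z}\chi_j\,\ddb B\wedge\omega^{n-r-1}=-\int_{\widetilde Z}i\partial\chi_j\wedge\bar\partial B\wedge\omega^{n-r-1}.
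$$
Both integrands are $O(B)$, and $B$ is integrable on $\widetilde Z$ by Lemma \ref{lem:L2}. The integrand on the right vanishes on $D(x,j)$. Letting $j\to\infty$ proves the claim.

It remains to integrate \eqref{eq:split} over $\widetilde Z$ and to apply \eqref{eq:swap}.
\end{proof}

\begin{theorem}\label{th:variance}
Let $Z\subset X$ be a subvariety of codimension $r$, and suppose that $g<s<\lambda/r$. Then
$$
\|h_s-1\|_2^2\leq\frac{rs}{\lambda-rs},\qquad\text{or equivalently}\qquad\|h_s\|_2^2\leq\frac{\lambda}{\lambda-rs}.
$$
\end{theorem}

\begin{proof}
The hypothesis implies $8r<g+1$, and hence $4r<g$. By Lemma \ref{lem:L2} and the completeness of $X$, Green's formula holds for $h_s$. Since $h_s\geq0$, Corollary \ref{cor:gap} and Proposition \ref{prop:sub} give
$$
\lambda\|h_s-1\|_2^2\leq\|\nabla h_s\|_2^2=-\int h_s\Delta h_s\,d\mu\leq rs\|h_s\|_2^2=rs\big(1+\|h_s-1\|_2^2\big).
$$
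All terms are finite, and we can solve for $\|h_s-1\|_2^2$.
\end{proof}

\section{Equidistribution, periods and volumes}\label{sec:proofs}
We now deduce the results of the introduction. Each of them corresponds to one choice of $s$ in Theorem \ref{th:variance}.

\subsection{Equidistribution}
\begin{proof}[Proof of Theorem \ref{th:main}]
The hypothesis gives $16000\,r\leq g\delta^2\leq g$. We take
$$
s=\frac{\lambda}{2r}=\frac{g(g+1)}{16r},\qquad \rho=\frac\delta5.
$$
Then $\sigma=s-g-1\geq g^2/(32r)$, and Theorem \ref{th:variance} gives $\|h_s-1\|_2\leq1$. We also have $\rho\leq\tanh(\delta/4)$, because $\delta\leq1$.

We construct four random points of $X$. The first point $z$ has law $\nu_Z$. The second point $x$ is obtained by lifting $z$ to $\HH_g$, sampling from $B_s(z,\cdot)\,d\vol$ and projecting to $X$. By \eqref{eq:unfold} its law is $h_s\mu$. Since
$$
\frac{\sigma\rho^2}4\geq\frac{g^2\delta^2}{3200\,r}\geq5g,
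$$
Lemma \ref{lem:tail} and \eqref{eq:distance} show that $d(z,x)>\delta/2$ has probability at most $81^ge^{-5g}\leq e^{-g/2}$.

The third point $x'$ is obtained from $x$ by the random step which defines $P_\rho$. Then $d(x,x')\leq\delta/2$, and $x'$ has law $(P_\rho h_s)\mu$. By Corollary \ref{cor:gap},
$$
\int|P_\rho h_s-1|\,d\mu\leq\|P_\rho(h_s-1)\|_2\leq e^{-g\delta^2/150}.
$$
This bounds the total variation distance between the law of $x'$ and $\mu$. We can therefore choose a fourth point $x''$ with law $\mu$ such that $x''\neq x'$ has probability at most $e^{-g\delta^2/150}$. The law of the pair $(z,x'')$ has the required properties. The estimate for $f$ follows by taking the expectation of $f(z)-f(x'')$.
\end{proof}

Corollary \ref{cor:zeros} follows as soon as $127\sqrt{(\log g)/g}\leq1$. For the finitely many remaining $g$ it is trivial.

\subsection{Periods and Seshadri constants}
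\begin{proof}[Proof of Theorem \ref{th:periods}]
We take $s=(g^2-1)/(8r)$. Then $s>g+1$ and $\lambda-rs=(g+1)/8$, so $\|h_s\|_2^2\leq g$. The factor in Lemma \ref{lem:mean} is
$$
\kappa=\frac{s}{s-g-1}=\Big(1-\frac{8r}{g-1}\Big)^{-1}.
$$
Let $t=\theta g/(\pi e\kappa)$ and $E=\{m\leq(1+1/g)\kappa t\}$. From \eqref{eq:BS} and $g!\geq(g/e)^g$ we get $\mu(E)\leq\frac e2\theta^g$.

Suppose that $m(z)\leq t$, and choose $0\neq v\in\ZZ^{2g}$ with $Q_z(v)\leq t$. If $x$ has law $B_s(z,\cdot)\,d\vol$, then the mean of $Q_x(v)$ is at most $\kappa t$. By Markov's inequality, $x$ lies in $E$ with probability at least $1/(g+1)$. We apply \eqref{eq:unfold} to the characteristic function of $E$ and obtain
$$
\nu_Z\{m\leq t\}\leq(g+1)\int_Eh_s\,d\mu\leq(g+1)\sqrt{g\,\mu(E)}\leq2(g+1)^{3/2}\theta^{g/2}.
$$
This is the first claim, and it contains the lower bound in the second claim.

For the upper bound we use a theorem of Kelmer and Yu \cite{KY21}. The number of primitive vectors of a random symplectic lattice in a ball of volume $V$ has mean $V/\zeta(2g)$ and variance $O(V)$, with an absolute implied constant. By Chebyshev's inequality and Stirling's formula, $\mu\{m>\theta g/(\pi e)\}\to0$ for every fixed $\theta>1$. Since $r=o(g)$, we can apply Theorem \ref{th:main} with $\delta\to0$ and $g\delta^2\to\infty$. The function $\log m$ is $1$-Lipschitz, so the same limit holds for $\nu_Z$.
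\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Seshadri}]
Here $g\geq10$. For $\theta=(g+1)^{-4/g}$ the bound of Theorem \ref{th:periods} equals $2/\sqrt{g+1}<1$. Hence $Z$ has a point $z$ with
$$
m(z)>(g+1)^{-4/g}\Big(1-\frac{8r}{g-1}\Big)\frac{g}{\pi e}.
$$
Lazarsfeld's inequality $\varepsilon(A_z)\geq\frac\pi4m(z)$ from \cite{Laz96} gives the desired bound at this point. Ampleness is an open condition in families, so the Seshadri constant at a very general point of $Z$ is at least $\varepsilon(A_z)$.
\end{proof}

\subsection{Volumes}
\begin{proof}[Proof of Theorem \ref{th:volume}]
We take $s=(g+\lambda/r)/2$ and put $R=\vol(X)/\vol(Z)$. In this proof the implied constants depend only on $g$. By Lelong's lower bound for the volume of an analytic set in a ball (see \cite[Chapter III]{Dem12}) and by homogeneity, we have $\vol(\widetilde Z\cap D(z,1))\gg1$ for all $z\in\widetilde Z$. It follows that $h_s\gg R$ on $D(z,1)$, and hence $B_sh_s(z)\gg R$. Now \eqref{eq:unfold} and Theorem \ref{th:variance} give
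\[
R\ll\int B_sh_s\,d\nu_Z=\|h_s\|_2^2\leq\frac{\lambda}{\lambda-rs}\ll1. \qedhere
\]
\end{proof}

We close by describing the limits of these results.

\begin{remark}
The order of magnitude of the admissible codimension cannot be improved. Let $Z\subset\cA_g$ be the locus of products with an elliptic curve, which has codimension $g-1$. On $Z$ we have $m\leq2/\sqrt3$ and $\varepsilon\leq1$. By \eqref{eq:BS}, the measure of the set of points at distance at most one from $Z$ tends to zero as $g\to\infty$. For fixed $g$, the number of components of the preimage of $Z$ at principal level $N$ is unbounded in $N$, and these components have equal volume. Thus Theorem \ref{th:volume} fails in codimension $g-1$ too. We do not know whether it holds in all codimensions $r\leq g-2$.
\end{remark}

\begin{remark}\label{rem:fixed}
Let $g\geq10$ and $\Gamma$ be fixed. Theorem \ref{th:periods} and Mahler's compactness criterion show that the measures $\nu_Z$ of all divisors form a tight family. Hence, for any sequence of modular forms, no part of the volume of the zero divisors escapes to the cusps. When $g$ is large, every limit measure is close to $\mu$ in the sense of Corollary \ref{cor:zeros}. For Hecke eigenforms of growing weight one expects that the limit is exactly $\mu$. Our argument makes no use of Hecke operators and does not prove this.
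\end{remark}

\end{document}
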